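\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\se}{\mathsf e}
\newcommand{\sq}{\mathsf q}
\newcommand{\sm}{\mathsf m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Soliton resolution and stability for periodic solutions of the Benjamin-Ono equation under localized perturbations}
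\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We study the Benjamin-Ono equation on the line with initial data which are the sum of a smooth periodic function and a Schwartz function, and prove two results.
(1) For data of any size, the solution resolves along every ray into solitons and a periodic solution. The Birkhoff coordinates of the latter are those of the background, rotated by a transmission coefficient. For finite gap backgrounds the asymptotics are uniform on the whole line.
(2) Finite gap solutions, in particular all periodic traveling waves, are stable in the supremum norm under small localized perturbations, up to a slowly varying phase. This phase is bounded in space and time, but in general not small. This answers a question of Chen, Grant, and Pelinovsky.

\tableofcontents

\section{Introduction}\label{intro}
This paper determines what becomes of a periodic solution of the Benjamin-Ono (BO) equation
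\begin{equation}\label{BO}
\partial_t u=\partial_x(|D|u-u^2),\qquad D=-i\partial_x,\qquad x\in\R,
\end{equation}
when a localized disturbance is added to its initial value. The equation describes long internal waves in deep water \cite{Ben}. Its periodic solutions are integrated by the Birkhoff coordinates of G\'erard and Kappeler \cite{GK}, and its decaying solutions split into solitons and radiation \cite{GGM}. We consider real data belonging to neither class,
$$
u_0=q_0+v,\qquad q_0\in C^\infty(\T),\quad \T=\R/2\pi\mathbb Z,\qquad v\in\cS(\R).
$$
By the symmetries of \eqref{BO} there is no loss in fixing the period, taking $q_0$ of mean zero, and considering $t\ge0$ only. Let $q$ be the periodic solution with $q(0)=q_0$. There is a unique global solution $u$ with $u(0)=u_0$ such that $u-q$ is continuous in time with values in every $H^m(\R)$ (Appendix \ref{appB}).

Some spectral quantities are needed for the statements. On $\R$ or $\T$, let $\Pi$ be the projector onto the space $L^2_+$ of functions with nonnegative frequencies. Put $T_uf=\Pi(uf)$ and $L_u=D-T_u$ on $L^2_+(\R)$. We write $L$ for $D-T_{q_0}$ on $L^2_+(\T)$, with inner product $\la f|g\ra=\frac1{2\pi}\int_0^{2\pi}f\bar g$. Its eigenvalues $\lambda_n$, its eigenfunctions $f_n$, the gap lengths $\gamma_n=\lambda_n-\lambda_{n-1}-1\ge0$, and the Birkhoff coordinates $\zeta_n$ are recalled in Appendix \ref{appA}.

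Let $d\le\infty$ be the number of open gaps, $n_1<n_2<\dots$ their indices, and $n_0=0$. The spectrum $\Sigma=\bigcup_n[\lambda_n,\lambda_n+1]$ of $L_{q_0}$ is the disjoint union of the bands
$$
I_j=[a_j,b_j],\qquad a_j=\lambda_{n_j},\quad b_j=a_j+k_j,\quad k_j=n_{j+1}-n_j,\qquad 0\le j<d,
$$
and, if $d<\infty$, of $I_d=[a_d,\infty)$ with $a_d=\lambda_{n_d}$. The Bloch functions are
$$
h(y,\lambda)=e^{i(\lambda-a_j)y}f_{n_j}(y)\quad(\lambda\in I_j),\qquad h_j=h(\cdot,a_j),\qquad \tilde h_j=h(\cdot,b_j).
$$
We denote by $(\cdot,\cdot)$ the inner product of $\ell^2$, linear in the first entry, and set
$$
M_{jk}=\la\tilde h_k|h_j\ra,\qquad \se_j=\la1|h_j\ra,\qquad \sq_k=\la q_0|\tilde h_k\ra,\qquad
\sm_j(\mu)=\frac{\se_j}{a_j-\mu},\qquad \cH(\mu)=(\sm(\mu),\se).
$$

For $\theta\in\T^d$ let $\Omega_\theta\alpha=(e^{-i\theta_j}\alpha_j)_{j<d}$. The {\em wave profile} is
\begin{equation}\label{Q}
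Q(\theta)=2\Re(\Omega_\theta\alpha,\sq),\qquad\text{where}\quad \alpha=\se+M\Omega_\theta\alpha .
\end{equation}
We will see that $q(t,x)=Q(\theta(t,x))$ with $\theta_j(t,x)=k_j(x+(a_j+b_j)t)$. For $\mu\notin\Sigma$ with $\cH(\mu)>0$ and $X\in\R$, the {\em soliton profile} is $W_\mu(\theta,X)=2\Re\big((\Omega_\theta\alpha,\sq)+r\big)-Q(\theta)$, where now, with $\sm=\sm(\mu)$,
\begin{equation}\label{W}
\alpha+r\sm=\se+M\Omega_\theta\alpha,\qquad \big(\cH(\mu)X+\tfrac i2\|\sm\|^2\big)r+i(\alpha,\sm)=0 .
\end{equation}
By Lemma \ref{solv} both linear systems have exactly one bounded solution, and $W_\mu=O(\la X\ra^{-1})$. For $q_0=0$ one finds the usual soliton $W_\mu=2c/(1+c^2X^2)$ of speed $c=-2\mu$.

Finally, for $\nu$ in the interior of $\Sigma$, the {\em transmission coefficient} of $v$ is
\begin{equation}\label{Gamma}
\Gamma(\nu)=1+i\int_\R v\,h^+\,\overline{h(y,\nu)}\,dy,\qquad h^+=h(\cdot,\nu)+(L_{q_0}-\nu-i0)^{-1}\Pi(vh^+),
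\end{equation}
where $h^+\in L^2(\la y\ra^{-4}dy)$. For all other real $\nu$ we put $\Gamma(\nu)=1$. Let $q^\nu$ be the periodic solution of \eqref{BO} whose initial Birkhoff coordinates are
$$
\overline{\Gamma(\nu)}\,\zeta_n(q_0)\quad\text{if }\lambda_n>\nu,\qquad\qquad \zeta_n(q_0)\quad\text{if }\lambda_n\le\nu .
$$

\begin{theorem}\label{thm1}
For any real $q_0\in C^\infty(\T)$ of mean zero and any real $v\in\cS(\R)$ the following holds.
\begin{description}
\item[(SR1)] The function $\Gamma$ is well defined, continuous on $\R$, and of modulus one. The eigenvalues $\mu$ of $L_{u_0}$ are simple, lie outside $\Sigma$, satisfy $\cH(\mu)>0$, and have no finite accumulation point. If $d<\infty$, there are finitely many.
\item[(SR2)] There are real numbers $x_\mu$ with the following property. For any $\Lambda\in\R$, all large $t$, and all $x$ with $\nu:=-x/2t\le\Lambda$,
\begin{equation}\label{main}
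u(t,x)=q^\nu(t,x)+\sum_{\mu\le\Lambda}W_\mu\big(\theta(t,x),\,x+2\mu t-x_\mu\big)+O(\cE).
\end{equation}
The sum runs over the eigenvalues of $L_{u_0}$, the implicit constant depends only on $q_0,v,\Lambda$, and
$$
\cE=\min\Big\{\frac1{\varrho\sqrt t},\ \frac1{\log t}\Big\},\qquad \varrho=\min\{1,{\rm dist}(\nu,\partial\Sigma)\}.
$$
\item[(SR3)] If $d<\infty$, one can take $\Lambda=\infty$. Thus \eqref{main} holds uniformly in $x\in\R$.
\end{description}
\end{theorem}

\begin{remark}
Since $|\Gamma|=1$, every $q^\nu$ lies on the invariant torus of $q$. Away from the solitons, this torus therefore attracts the solution locally in space, however large $v$ is. No genericity or nonresonance condition is imposed, and the rays corresponding to band edges are included.
\end{remark}

For small perturbations we control the solution at all times.

\begin{theorem}\label{thm2}
Let $1\le d<\infty$. There are $\e_0,C>0$, depending only on $q_0$, such that the following holds for any real $v\in\cS(\R)$ with $\e:=\|v\|_{H^2}+\|\la x\ra^4v\|_{L^\infty}\le\e_0$.
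\begin{description}
\item[(St1)] There is a continuous function $\Theta:[0,\infty)\times\R\to\R^d$, smooth in $x$, such that
$$
\big|u(t,x)-Q\big(\theta(t,x)-\Theta(t,x)\big)\big|+|\partial_x\Theta(t,x)|\le C\e\qquad\forall\,t\ge0,\ x\in\R,
$$
and $\sup_{t,x}|\Theta(t,x)|<\infty$.
\item[(St2)] If $|\int v|h_j|^2dx|>C\e^2$ for some $j<d$, then $\Gamma$ takes the value $-1$ on $I_j$.
\end{description}
\end{theorem}

\noindent
{\em Application to traveling waves.} The nonconstant periodic traveling waves are the solutions with $d=1$. For them $Q(\theta)=q_0(\theta/k_0)$ and the speed is $c=-(a_0+b_0)$. Chen, Grant, and Pelinovsky \cite{CGP} proved their orbital stability under perturbations of any fixed multiple period. They asked whether these waves are stable under decaying perturbations, and whether the translational modulation is bounded in space and time. By (St1) both answers are affirmative in the norms used here: $u$ stays within $C\e$ of $q_0(x-ct-\Theta/k_0)$, and $\Theta$ is bounded.

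The modulation cannot be taken small or independent of $x$. By (St2) and \eqref{main}, there are arbitrarily small $v$ which shift the wave by half a wavelength along some ray, while it is not shifted far to the right. For these,
$$
\liminf_{t\to\infty}\ \inf_{s\in\R}\|u(t)-q_0(\cdot-s)\|_{L^\infty}\ \ge\ \tfrac12\|q_0-q_0(\cdot-\pi/k_0)\|_{L^\infty}>0 .
$$

\noindent
{\em Outline of the proofs.} We start from an idea of Kappeler and Montalto \cite{KM}. They describe perturbations of a finite gap potential in coordinates built from its Lax eigenfunctions. Above the last gap these are Fourier modes multiplied by $g_\infty=e^{i\partial_x^{-1}q_0}$. Hence the change of coordinates is to leading order a Fourier transform modified by a phase factor, and the Hankel operators which arise are smoothing.

We use the analogue on the line, the transform $\F$ with kernel $\overline{h(y,\lambda)}$. The symplectic corrector of \cite{KM} is not needed. Instead we apply $\F$ to the commutation relation underlying G\'erard's explicit formula \cite{G}. The value $u(t,x)$ can then be read off from the solution of a linear first order equation on $\Sigma$, whose values at the ends of the bands are coupled by $M$. Hankel smoothing makes this representation valid at real $x$, and $g_\infty$ gives uniformity at high frequencies. For large $t$, the perturbation acts only at the stationary point $\lambda=\nu$, where it multiplies the solution by $\Gamma(\nu)$.

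\smallskip
\noindent
{\em Comments.} Bukieda and de Rijk \cite{BdR} proved modulational stability of the cnoidal waves of the KdV equation under small localized perturbations. Their phase is bounded in $L^2$ by a multiple of $1+t$. Convergence to a modulated wave was established by Riemann-Hilbert methods for the Toda lattice \cite{KT,KrT} and for the KdV equation \cite{MT}, on finite gap backgrounds. For the BO equation, soliton resolution \cite{GGM} and asymptotic stability of multisolitons \cite{BKV} are known for $q_0=0$. The idea of combining the explicit formula with scattering theory is taken from \cite{GGM}. For localized perturbations of $q_0\ne0$, the earlier results we know of concern local well-posedness \cite{J}, the linearized equation (see \cite{CGP}), and exact solutions \cite{DK,CP}.

Several further ideas are borrowed. Linear systems of the type \eqref{Q} go back to \cite{DK}. The uniqueness argument in Lemma \ref{solv} is akin to the stability principle of \cite{GL}. Lemma \ref{eig} extends an identity of Wu \cite{Wu}, and Proposition \ref{small} uses the time delay relation of \cite{Sm}.

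Our results have the following limits. For $d=\infty$ the regime $x/t\to-\infty$ is not treated. In contrast with \cite{BdR}, Theorem \ref{thm2} requires smallness in a weighted norm and gives a conclusion in $L^\infty$. The bound on $\Theta$ may depend on $v$.

\smallskip
\noindent
{\em Notations.} We write $\la x\ra=(1+x^2)^{1/2}$, $\hat f(\xi)=\int fe^{-i\xi y}dy$, and $\la\phi,w\ra=\int_\Sigma\phi\bar w\,d\lambda$. A function $\phi$ on $\Sigma$ has boundary values $\phi_a=(\phi(a_j))_j$ and $\phi_b=(\phi(b_j))_{j<d}$. Sequences indexed like these are called rapidly decreasing if they decay faster than any power of $\la a_j\ra$, respectively $\la b_j\ra$. The diagonal matrices with entries $a_j$ and $b_j$ are $\sa$ and $\sbb$. By $\cS(\Sigma)$ we mean the functions which are smooth on each closed band and decrease rapidly with all derivatives. This space is dense in $Y:=H^2(\Sigma)$, whose antidual with respect to $\la\cdot,\cdot\ra$ is $Y^*$. Finally, $G$ is the operator on $L^2_+(\R)$ with $\widehat{Gf}=i\hat f'$ on $(0,\infty)$ and domain $\{f:\hat f\in H^1(0,\infty)\}$. Equivalently, $Gf=yf-\frac i{2\pi}\hat f(0)$.

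\smallskip
\noindent
{\em Organization.} Section \ref{secF} introduces $\F$, and Section \ref{secrep} expresses $u$ in the resulting coordinates. The linear equation obtained there is analyzed in Sections \ref{secR} and \ref{secS}. The theorems are deduced in Section \ref{secproofs}. The appendices contain the facts on the Lax operator that we use.

\section{The map $\F$}\label{secF}
This section treats the objects attached to the background, beginning with the matrix $M$.

\begin{lemma}\label{M}
(i) One has $\|\se\|=1$, $M^*M={\rm Id}$, $M^*\se=0$, and, for rapidly decreasing $\beta$,
\begin{equation}\label{aM}
(\sa M-M\sbb)\beta=-(\beta,\sq)\se .
\end{equation}
(ii) The sequences $\se,\sq$ are rapidly decreasing. Moreover $M=M^0+M^1$, where $M^0_{jk}=\delta_{j,k+1}$ and $|M^1_{jk}|\lesssim_m\la a_j\ra^{-m}\la b_k\ra^{-m}$ for every $m$.\\
(iii) The $k$th column of $M$ is $-\bar\sq_k\sm(b_k)$, and $\cH\le0$ on $I_j\setminus\{a_j\}$ for every $j$.
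\end{lemma}
\begin{proof}
(i) Both $(f_n)_{n\ge0}$ and $(1,(e^{ix}f_n)_{n\ge0})$ are orthonormal bases of $L^2_+(\T)$. Delete their common elements $f_n=e^{ix}f_{n-1}$, $\gamma_n=0$. This leaves two orthonormal bases, $(h_j)$ and $(1,(\tilde h_k))$, of the same subspace, and the first three identities follow. From $L(e^{ix}f)=e^{ix}(L+1)f-\la e^{ix}f|q_0\ra$ we get $L\tilde h_k=b_k\tilde h_k-\bar\sq_k$. Hence $(a_j-b_k)M_{jk}=-\bar\sq_k\se_j$, which is \eqref{aM}.

(ii) The functions $1$ and $\Pi(e^{-ix}q_0)$ belong to the domain of every power of $L$, so $\se$ and $\sq$ decrease rapidly. For $j\ne k+1$ one has $|a_j-b_k|\ge1$, hence $|M_{jk}|\le|\sq_k\se_j|$. The columns are unit vectors and $M_{k+1,k}>0$ by \eqref{norm}. Thus $0\le1-M_{k+1,k}\le|\sq_k|^2$.

(iii) The formula for the column was obtained in (i). Since $M^*\se=0$, it gives $\cH(b_k)=0$. The function $\cH(\mu)=\sum|\se_j|^2/(a_j-\mu)$ increases between its poles, and it is negative for $\mu>a_d$ if $d<\infty$.
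\end{proof}

\begin{lemma}\label{solv}
Let $\mu\notin\Sigma$ and $\cH(\mu)>0$. For $\theta\in\T^d$, $X\in\R\cup\{\infty\}$, $\mathsf f\in\ell^1$, and $c\in\C$, the system
\begin{equation}\label{system}
\alpha+r\sm-M\Omega_\theta\alpha=\mathsf f,\qquad r+\frac{i(\alpha,\sm)}{\cH(\mu)X+\frac i2\|\sm\|^2}=c
\end{equation}
has a unique solution in $\ell^\infty\times\C$. It satisfies $\|\alpha\|_{\infty}+|r|\lesssim\|\mathsf f\|_{1}+|c|$, uniformly in $\theta$ and $X$.
\end{lemma}
For $X=\infty$ and $c=0$ one has $r=0$. As any $\mu<a_0$ is admissible, the lemma also covers \eqref{Q}. It implies $|W_\mu(\theta,X)|\lesssim\la X\ra^{-1}$ and $|Q(\theta)-Q(\theta')|\lesssim\sum_j|\theta_j-\theta_j'|$.
\begin{proof}
By recursion in $j$, ${\rm Id}-M^0\Omega_\theta$ has an inverse $\ell^1\to\ell^\infty$ of norm one. Since $M^1:\ell^\infty\to\ell^1$ is compact, the Fredholm alternative applies.

Consider a solution with $\mathsf f=0$, $c=0$, and put $\beta=\Omega_\theta\alpha$. The second equation gives $2\Re\big(\bar r(\alpha,\sm)\big)+|r|^2\|\sm\|^2=0$. If $d<\infty$, taking norms in $\alpha+r\sm=M\beta$ therefore gives $\alpha_d=0$.

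If $d=\infty$, then $\alpha_{j+1}-\beta_j$ decreases rapidly, so $|\alpha_j|=A+O(\la b_j\ra^{-m})$ for some $A\ge0$ and all $m$. Let $\alpha^{(n)}$ and $\beta^{(n)}$ be the truncations to $j\le n$ and $j<n$, respectively. The sequences $\alpha^{(n)}+r\sm$ and $M\beta^{(n)}$ are bounded in $\ell^\infty$, and their difference tends to zero in $\ell^1$. So the difference of their squared $\ell^2$-norms tends to zero, which means $A=0$.

In both cases Lemma \ref{M}(i) now yields $(\alpha,\se)=-r\cH(\mu)$ and
$$
((\sbb-\mu)\beta,\beta)=((\sa-\mu)M\beta,M\beta)=((\sa-\mu)\alpha,\alpha)-|r|^2\cH(\mu).
$$
Hence $\sum_{j<d}k_j|\alpha_j|^2+\cH(\mu)|r|^2=0$, and the solution vanishes.

Suppose the bound is not uniform. Then there are solutions of norm one whose data tend to zero. Along a subsequence, $\theta,X,\alpha,r$ converge coordinatewise. The limit solves the homogeneous system and hence vanishes. By dominated convergence, $M^1\Omega_\theta\alpha-r\sm\to0$ in $\ell^1$. So $\|\alpha\|_\infty\to0$, a contradiction.
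\end{proof}

We now define
$$
\F f(\lambda)=\int_\R f(y)\overline{h(y,\lambda)}\,dy,\qquad\lambda\in\Sigma .
$$
If $d<\infty$, then on $I_d$ this is the Fourier transform of $\overline{g_\infty}f$, by \eqref{ginf}.

\begin{lemma}\label{bloch}
(i) $\F=\F\Pi$, the map $(2\pi)^{-1/2}\F:L^2_+(\R)\to L^2(\Sigma)$ is unitary, and $\F L_{q_0}=\lambda\F$.\\
(ii) If $f\in{\rm dom}\,G$, then $\phi=\F f$ belongs to $H^1(\Sigma)$, $\F Gf=i\phi'$, and
\begin{equation}\label{vertex}
\phi_a=\hat f(0)\,\se+M\phi_b,\qquad \sum_{m\ge1}\hat f(m)\la e^{imx}|q_0\ra=(\phi_b,\sq).
\end{equation}
(iii) $\F$ maps $L^2(\la y\ra^4dy)$ boundedly to $Y$, and $\cS(\R)$ continuously to $\cS(\Sigma)$.
\end{lemma}
\begin{proof}
Put $p_\xi=\sum_{m\ge0}\hat f(m+\xi)e^{imx}$. Then $\F f(\lambda_n+\xi)=\la p_\xi|f_n\ra$ for $0<\xi<1$. The operators $L_{q_0}$ and $G$ act on $p_\xi$ as $L+\xi$ and $i\partial_\xi$. This gives (i) and the formula for $\F G$.

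Since $p_0=\hat f(0)+e^{ix}p_1$, the values of $\phi$ at the ends of $[\lambda_n,\lambda_n+1]$ are $\la p_0|f_n\ra$ and $\la p_0|e^{ix}f_n\ra$. They match at closed gaps. Expanding the projection of $p_0$ in the two bases from the proof of Lemma \ref{M} gives \eqref{vertex}. Here we use that $\Pi q_0=-L1$ lies in their span and is orthogonal to $1$.

Item (iii) follows from $\lambda^m(i\partial_\lambda)^k\F f=\F L_{q_0}^m\Pi(y^kf)$.
\end{proof}

Under $\F$ the operator $L_{u_0}$ becomes $\lambda-V$, where
$$
V=\tfrac1{2\pi}\F v\F^*:Y^*\to Y,\qquad\|V\|\lesssim\|\la y\ra^4v\|_{L^\infty},\qquad\la\phi,V\tilde\phi\ra=\overline{\la\tilde\phi,V\phi\ra}.
$$
Note that $V$ maps $\cS(\Sigma)$ to itself.

\begin{lemma}\label{eig}
Any eigenvalue $\mu$ of $L_{u_0}$ is simple and isolated, $\mu\notin\Sigma$, and $\cH(\mu)>0$. There is an eigenfunction $\phi^\mu\in\cS(\Sigma)$ of $\lambda-V$ such that, with $w^\mu=V\phi^\mu$,
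\begin{equation}\label{eigid}
\phi^\mu_a-M\phi^\mu_b=\sm(\mu),\qquad(\phi_b^\mu,\sq)+(w_a^\mu,\se)=1,\qquad\|\phi^\mu\|_{L^2}^2=\cH(\mu).
\end{equation}
\end{lemma}
\begin{proof}
An eigenfunction $\varphi$ belongs to every $H^m$. So $\phi=\F\varphi$ satisfies $(\lambda-\mu)\phi=w:=\F(v\varphi)\in\cS(\Sigma)$. If $\mu\in\Sigma$, then $\phi\in L^2$ forces $w(\mu)=0$. In every case $\phi\in\cS(\Sigma)$.

By \eqref{vertex}, $w_a=(w_a,\se)\se+Mw_b$. Put $\mathsf p=\phi_a-M\phi_b$. Then \eqref{aM} gives
$$
(\sa-\mu)\mathsf p=c\,\se,\qquad c:=(\phi_b,\sq)+(w_a,\se).
$$
The number $\la iw',\phi\ra=2\pi\int yv|\varphi|^2dy$ is real. Integrating $2\Re(w'\bar\phi)=|\phi|^2+((\lambda-\mu)|\phi|^2)'$ over $\Sigma$, we therefore obtain
$$
\|\phi\|_{L^2}^2=(w_a,\phi_a)-(w_b,\phi_b)=(w_a,\mathsf p)=\bar c\,(\phi_a,\se)=\bar c\,(\mathsf p,\se).
$$
So $c\ne0$. As $c$ is linear in $\varphi$, the eigenvalue is simple, and we normalize $c=1$. No $\se_j$ vanishes, so $\mu\ne a_j$ for all $j$, and \eqref{eigid} follows. By Lemma \ref{M}(iii), $\mu\notin\Sigma$. Since $T_v$ is relatively compact, $\Sigma$ is the essential spectrum of $L_{u_0}$. Hence $\mu$ is isolated.
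\end{proof}

\section{The BO solution in the coordinates given by $\F$}\label{secrep}
Here the computation of $u(t,x)$ is reduced to a linear problem on $\Sigma$.

\begin{proposition}\label{rep}
For any $t>0$ and $x\in\R$ there are a bounded smooth function $\phi$ on $\Sigma$ and $w\in\cS(\Sigma)$ such that
\begin{gather}
i\phi'=(x+2t\lambda)\phi-2tw,\qquad w=V\phi,\label{ode}\\
\phi_a=\se+M\phi_b,\qquad u(t,x)=2\Re\big((\phi_b,\sq)+(w_a,\se)\big).\label{formula}
\end{gather}
Here $w=V\phi$ means that $\la w,g\ra=\la\phi,Vg\ra$ for all $g\in\cS(\Sigma)$.
\end{proposition}
\begin{proof}
{\em The formula off the real axis.} Let $z=x+i\eta$ with $0<\eta\le1$, and let $\psi$ be given by Lemma \ref{psi}. Thus
\begin{equation}\label{eqpsi}
G\psi=\bar z\psi+2tL_{u_0}\psi,\qquad\hat\psi(0)=1 .
\end{equation}
Write $[f,g]=2\pi\int f\bar g\,dy$, and let $u(t,z)$ be the Poisson extension of $u(t)$. Pairing \eqref{eqpsi} with $L_{u_0}\psi$ and using \eqref{poisson}, we get $2\Im[G\psi,L_{u_0}\psi]=u(t,z)-\frac1{2\eta}$. On the other hand,
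$$
2\Im[G\psi,D\psi]=\int_0^\infty\xi\,\partial_\xi|\hat\psi|^2d\xi=-\frac1{2\eta},\qquad
\Im[G\psi,v\psi]=-\Re\int v\psi\,dy .
$$
Grouping the Fourier modes $m$ and $-m$ of $q_0$, we also find
$$
\Im[G\psi,q_0\psi]=\Re\sum_{m\ge1}\la e^{imx}|q_0\ra\int_0^\infty\partial_\xi\big(\hat\psi(\xi+m)\overline{\hat\psi(\xi)}\big)d\xi=-\Re\sum_{m\ge1}\hat\psi(m)\la e^{imx}|q_0\ra .
$$
By Lemma \ref{bloch}, the functions $\phi_\eta=\F\psi$ and $w_\eta=\F(v\psi)$ therefore satisfy \eqref{ode} with $\bar z$ in place of $x$, and \eqref{formula} with $u(t,z)$ in place of $u(t,x)$.

{\em The limit $\eta\to0$.} We keep $t,x$ fixed. All bounds below are uniform in $\eta$. By Lemma \ref{psi}, $\psi$ is bounded in $H^{-1}$. Equation \eqref{eqpsi} reads
$$
2tD\psi=(y-\bar z+2tu_0)\psi-\tfrac i{2\pi}-2t(1-\Pi)(u_0\psi).
$$
The Hankel operator $(1-\Pi)u_0\Pi$ maps $H^{-1}$ to every $H^m$. Indeed, all moments of the measure $|\hat u_0|$ are finite, and $|\xi|+|\xi'|=|\xi-\xi'|$ when $\xi\le0\le\xi'$. By induction, $\la y\ra^{-m}\psi$ is bounded in $H^{m-1}$ for every $m\ge0$. So $w_\eta$ is bounded in $\cS(\Sigma)$.

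Next, $\la\lambda\ra^{-1}\phi_\eta$ is bounded in $L^2$, and $\big|\partial_\lambda|\phi_\eta|+\eta|\phi_\eta|\big|\le2t|w_\eta|$. This gives first $|\phi_\eta|\lesssim\la\lambda\ra$ and then, by Lemma \ref{M}(ii),
$$
|\phi_\eta(a_{j+1})|\le|\phi_\eta(b_j)|+C\la b_j\ra^{-2},\qquad \sup_{I_j}|\phi_\eta|\le|\phi_\eta(a_j)|+2t\|w_\eta\|_{L^1(I_j)} .
$$
Hence $\phi_\eta$ is bounded in $L^\infty$. Along a sequence $\eta\to0$, $w_\eta$ converges in $\cS(\Sigma)$ and $\phi_\eta$ converges locally uniformly. All identities pass to the limit by dominated convergence.
\end{proof}

\begin{corollary}\label{rotate}
Let $\tilde q$ be the periodic solution with initial Birkhoff coordinates $\tilde\zeta_{n_j}=e^{is_j}\zeta_{n_j}(q_0)$, $j\ge1$, all others being zero. Put $s_0=0$. Then $\tilde q(t,x)=Q\big((\theta_j(t,x)+s_{j+1}-s_j)_{j<d}\big)$.
\end{corollary}
\begin{proof}
For $v=0$, \eqref{ode} gives $\phi_b=\Omega_{\theta(t,x)}\phi_a$. So $q(t,x)=Q(\theta(t,x))$. We apply this to $\tilde q$, which has the same bands. By \eqref{zeta}, its vector $\se$ has entries $e^{is_j}\se_j$. By Lemma \ref{M}(iii) and $M_{k+1,k}>0$, the entries of its $M$ and $\sq$ are $e^{i(s_j-s_{k+1})}M_{jk}$ and $e^{is_{k+1}}\sq_k$. It remains to substitute $e^{is_j}\alpha_j$ for $\alpha_j$ in \eqref{Q}.
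\end{proof}

\section{The operator $R$}\label{secR}
This section is devoted to the solution operator of the differential equation in \eqref{ode}. Fix $\Lambda\in\R$, or $\Lambda=\infty$ if $d<\infty$. From now on $t\ge1$, $\nu=-x/2t\le\Lambda$, $\sigma=\lambda-\nu$, and $\theta=\theta(t,x)$. For $\lambda\in I_j$ put
$$
E(\lambda)=e^{-it(\sigma^2-(a_j-\nu)^2)},\qquad Rf(\lambda)=2itE(\lambda)\int_{a_j}^\lambda\bar Ef,\qquad(\alpha E)(\lambda)=\alpha_jE(\lambda).
$$
Then $E(b_j)=e^{-i\theta_j}$, and the differential equation takes either of the forms
\begin{equation}\label{duhamel}
\sigma\phi=w+\tfrac i{2t}\phi',\qquad\qquad\phi=\phi_aE+Rw .
\end{equation}

Choose $0<r_0<1/4$ such that all open gaps meeting $(-\infty,\Lambda+1]$ are longer than $2r_0$. Then $[\nu-r_0,\nu+r_0]$ meets at most one band. We call this band {\em active} and denote its index by $*$. Let $\chi=\chi(\sigma)$ be a real smooth cutoff, supported in $|\sigma|<r_0$ and equal to one near $\sigma=0$.

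For $f\in Y$ and $\nu\notin\Sigma$, we define $f(\nu)$ by continuing $f$ from the active band along its tangent line. If no band is active, we put $f(\nu)=0$, and terms carrying the index $*$ are absent. Define $\delta_\nu\in Y^*$ and $P_\nu:Y\to Y^*$ by $\la\delta_\nu,g\ra=\overline{g(\nu)}$ and $P_\nu f=f(\nu)\delta_\nu$. Taylor's formula near $\nu$ and the Cauchy-Schwarz inequality away from $\nu$ give
\begin{equation}\label{flat}
f=f(\nu)\chi+\sigma f^\flat,\qquad\|f^\flat\|_{W^{1,1}(\Sigma)}\lesssim\|f\|_Y .
\end{equation}

Let $K_\nu:Y\to Y^*$ be the Hermitian operator
$$
\la K_\nu f,g\ra=\int_\Sigma\frac{f\bar g-f(\nu)\overline{g(\nu)}\chi^2}{\sigma}\,d\lambda=\la f,g^\flat\ra+\overline{g(\nu)}\la f^\flat,\chi\ra .
$$
It is compact, since bounded sets of $Y$ are locally precompact in $C^1$ and $1/\sigma$ vanishes at infinity. As long as the same band is active, $\delta_\nu$ and $K_\nu$ are Lipschitz in $\nu$. For $K_\nu$, take $\sigma$ as variable of integration. The integrand is then bounded, and its $\nu$-derivative is $O(|\sigma|^{-1/2})$ near $0$ because $H^2\subset C^{1,1/2}$.

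Finally, set $\kappa=\int_\Sigma E\chi$ and $\ell=\la R\chi,\chi\ra$. For $\nu\notin\partial\Sigma$, set
$$
\ell_\infty=\int_\Sigma\frac{\chi^2}{\sigma-i0}\,d\lambda,\qquad R_\infty=(\sigma-i0)^{-1}=K_\nu+\ell_\infty P_\nu .
$$

\begin{lemma}\label{osc}
With constants depending only on $q_0$ and $\Lambda$, the following holds.\\
(i) $\sum_j\big|\int_{I_j}\bar Ef-\delta_{j*}\bar\kappa f(\nu)\big|\lesssim t^{-1}\|f\|_Y$. Hence $\alpha E=\alpha_*\kappa\,\delta_\nu+O(t^{-1}\|\alpha\|_\infty)$ in $Y^*$.\\
(ii) $|\kappa|\lesssim t^{-1/2}$ and $t|\kappa|^2=\pi1_\Sigma(\nu)+O(1/(\varrho\sqrt t))$.\\
(iii) $\|Rf\|_{L^\infty}\lesssim t^{1/2}\|f\|_Y$, and $R=K_\nu+\ell P_\nu+O(t^{-1/2})$ as an operator $Y\to Y^*$.\\
(iv) $|\ell|=|\log(\varrho+t^{-1/2})|+O(1)$ and $|\ell_\infty|=|\log\varrho|+O(1)$. If $\varrho\sqrt t\ge1$, then $|\ell-\ell_\infty|\lesssim1/(\varrho\sqrt t)$.
\end{lemma}
Integrals over an unbounded band are understood as improper integrals.
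\begin{proof}
All bands have length at least one, so $\sum_j\|g\|_{L^\infty(I_j)}\lesssim\|g\|_{W^{1,1}}$. Since $\bar E'=2it\sigma\bar E$,
\begin{equation}\label{ibp1}
R(\sigma g)=g-g_aE-E\int_{a_j}^\lambda\bar Eg'\qquad\text{on }I_j .
\end{equation}
With \eqref{flat} this proves (i). Van der Corput's lemma gives $|\int_JE\chi|\lesssim t^{-1/2}$ for any interval $J\subset\Sigma$, and the $L^\infty$-bound in (iii) follows. Item (ii) holds because $\int_\R e^{-it\sigma^2}\chi\,d\sigma=\sqrt{\pi/t}\,e^{-i\pi/4}+O(t^{-1})$, while intervals on which $|\sigma|\ge\varrho$ contribute $O(1/(t\varrho))$.

If $\phi$ is bounded and satisfies \eqref{duhamel}, an integration by parts gives, for rapidly decreasing $g$,
\begin{equation}\label{ibp2}
\la\phi,\sigma g\ra=\la w,g\ra+O\big(t^{-1}\|\phi\|_{L^\infty}\|g\|_{W^{1,1}}\big).
\end{equation}
Now write, for $g\in\cS(\Sigma)$,
$$
\la Rf,g\ra=\la Rf,\sigma g^\flat\ra+\overline{g(\nu)}\la R(\sigma f^\flat),\chi\ra+\ell f(\nu)\overline{g(\nu)} .
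$$
Up to $O(t^{-1/2}\|f\|_Y\|g\|_Y)$, the first term equals $\la f,g^\flat\ra$ by \eqref{ibp2}. Up to the same error, the second equals $\overline{g(\nu)}\la f^\flat,\chi\ra$ by \eqref{ibp1}, Fubini's theorem, and van der Corput's bound. This proves (iii).

For (iv) we may assume that a band is active. Repeat the last computation on $J=I_*\cap[\nu-1,\nu+1]$, with $f=g=1$. With $[A,B]=\sqrt t\,(J-\nu)$, it gives
$$
\ell+\int_J\frac{1-\chi^2}\sigma+O(t^{-1/2})=\int_A^B\Phi(s)\,ds-\Phi(A)e^{iA^2}\int_A^Be^{-is^2}ds,\qquad\Phi(s):=2ie^{-is^2}\int_{-\infty}^se^{ir^2}dr .
$$
One has $\Phi(s)=1/s+O(|s|^{-3})$ as $s\to-\infty$, and $\Phi(s)+\Phi(-s)=2i\sqrt\pi e^{i\pi/4}e^{-is^2}$. Therefore $\int_0^s\Phi=\log|s|+c_\pm+O(1/|s|)$ as $s\to\pm\infty$, with $c_+-c_-=i\pi$. The term containing $\Phi(A)$ is $O(1/\la A\ra)$. Since $\min\{|A|,|B|\}=\varrho\sqrt t$ and $\max\{|A|,|B|\}$ is comparable to $\sqrt t$, item (iv) follows.
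\end{proof}

In particular, the function $\phi$ of Proposition \ref{rep} belongs to $Y^*$, and $w=V\phi$ holds in the sense of Section \ref{secF}. Next we invert ${\rm Id}-VR$ on $Y$.

\begin{lemma}\label{invert}
(i) Statement {\bf (SR1)} holds.\\
(ii) Let $\mathcal N\subset(-\infty,\Lambda]$ be closed and free of eigenvalues of $L_{u_0}$. For large $t$ and $\nu\in\mathcal N$ there is $\omega=\omega(t,\nu)$ with
$$
1+2it|\kappa|^2\omega=\Gamma(\nu)+O(\cE),
$$
such that any solution of $({\rm Id}-VR)w=cV\delta_\nu+f$, with $c\in\C$ and $f\in Y$, satisfies
$$
\|w\|_Y\lesssim|c|+\|f\|_Y\log t,\qquad w(\nu)=c\,\omega+O(\|f\|_Y).
$$
The bounds are uniform in $\nu\in\mathcal N$.
\end{lemma}
\begin{proof}
Whenever the inverse exists, we put $\omega=(({\rm Id}-VR)^{-1}V\delta_\nu)(\nu)$. We define $\omega_\infty$ in the same way with $R_\infty$.

{\em Points $\nu\notin\partial\Sigma$.} Here $VR_\infty$ is compact and continuous in $\nu$. Suppose $w=VR_\infty w$. Then $\la R_\infty w,w\ra$ is real, while its imaginary part is $\pi1_\Sigma(\nu)|w(\nu)|^2$. So $R_\infty w=w/\sigma$ is in $L^2$ and is annihilated by $\lambda-V-\nu$. Thus ${\rm Id}-VR_\infty$ is invertible exactly when $\nu$ is not an eigenvalue.

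Let $\mathcal R=\frac1{2\pi}\F^*R_\infty\F=(L_{q_0}-\nu-i0)^{-1}\Pi$. By the identity $({\rm Id}-AB)^{-1}={\rm Id}+A({\rm Id}-BA)^{-1}B$, inverting ${\rm Id}-VR_\infty$ is equivalent to inverting ${\rm Id}-\mathcal Rv$ on $L^2(\la y\ra^{-4}dy)$. By Lemma \ref{eig}, the equation in \eqref{Gamma} is therefore uniquely solvable. The function $w=\frac1{2\pi}\F(vh^+)$ satisfies $w=V(\delta_\nu+R_\infty w)$, and so
\begin{equation}\label{Gomega}
\Gamma(\nu)=1+2\pi i\,1_\Sigma(\nu)\,\omega_\infty .
\end{equation}
For $\nu$ in the interior of $\Sigma$, the reality of $\la\delta_\nu+R_\infty w,w\ra$ gives $\Im\omega_\infty=\pi|\omega_\infty|^2$. This means $|\Gamma|=1$.

{\em Large $|\nu|$.} As $\nu\to-\infty$, $\|R_\infty\|\to0$. Let $d<\infty$ and $\nu\to+\infty$. Then $R_\infty$ stays bounded. On $I_d$ the map $\F$ is the Fourier transform modified by $\overline{g_\infty}$, so
$$
\mathcal R=\mathcal R_0+O(1/\nu),\qquad\mathcal R_0=g_\infty(D-\nu-i0)^{-1}\overline{g_\infty},
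$$
with the error measured in the operator norm of $L^2(\R)$. The kernel of $\mathcal R_0$ has modulus $1_{y>y'}$. Hence $\mathcal R_0v$ is a Volterra operator, and its Neumann series converges uniformly in $\nu$. In both limits $({\rm Id}-VR_\infty)^{-1}$ stays bounded, and there are no eigenvalues.

Outside any neighborhood of $\partial\Sigma$, Lemma \ref{osc} gives $R-R_\infty=O(t^{-1/2})$. There, (ii) now follows from \eqref{Gomega} and Lemma \ref{osc}(ii).

{\em Near an edge $\nu_0\in\partial\Sigma$.} We claim that ${\rm Id}-V(K_{\nu_0}+lP_{\nu_0})$ is invertible for $l=0$ or for $l=1$. Otherwise there are nonzero $w_l=V(K_{\nu_0}+lP_{\nu_0})w_l$, $l=0,1$. Since $V$ is Hermitian,
$$
\la K_{\nu_0}w_0,w_1\ra=\overline{\la(K_{\nu_0}+P_{\nu_0})w_1,w_0\ra}=\la(K_{\nu_0}+P_{\nu_0})w_0,w_1\ra .
$$
So $w_l(\nu_0)=0$ for some $l$. Then $w_l/\sigma\in L^2$ is an eigenfunction with eigenvalue $\nu_0\in\Sigma$, contrary to Lemma \ref{eig}.

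Fix $l$ as in the claim. For $\nu$ near $\nu_0$ and large $t$, the operator $T={\rm Id}-V(R-(\ell-l)P_\nu)$ has a uniformly bounded inverse, by Lemma \ref{osc}(iii). Put $\varrho_t=\varrho+t^{-1/2}$ and
$$
\tau=(T^{-1}V\delta_\nu)(\nu),\qquad\Delta=1-(\ell-l)\tau .
$$
Then $\tau=\tau_0+O(\varrho_t)$ for a constant $\tau_0$. We use Lemma \ref{osc}(iv) as $\varrho_t\to0$. If $\tau_0=0$, then $\Delta\to1$. If $\tau_0\ne0$, then $|\Delta|$ is comparable to $|\log\varrho_t|$. In either case, for small $\varrho_t$,
\begin{equation}\label{Delta}
|\Delta|\ge1/2,\qquad|\tau/\Delta|\lesssim1/|\log\varrho_t| .
\end{equation}
The equation in (ii) is equivalent to $w=(c+(\ell-l)w(\nu))T^{-1}V\delta_\nu+T^{-1}f$. Evaluating at $\nu$ gives $\Delta\,w(\nu)=c\tau+(T^{-1}f)(\nu)$. Hence ${\rm Id}-VR$ is invertible, $\omega=\tau/\Delta$, and the bounds on $w$ hold.

For $\nu\ne\nu_0$ the same argument applies to $R_\infty$, with $\varrho$ in place of $\varrho_t$ and quantities $\tau_\infty,\Delta_\infty$. So there are no eigenvalues near $\nu_0$, and $\Gamma(\nu)\to1$ as $\nu\to\nu_0$. Together with Lemma \ref{eig} this proves (i).

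If $\varrho\sqrt t\ge1$, then
$$
\omega-\omega_\infty=\frac{\tau-\tau_\infty+\tau\tau_\infty(\ell-\ell_\infty)}{\Delta\Delta_\infty}=O\Big(\frac1{\varrho\sqrt t}\Big).
$$
If $\varrho\le t^{-1/4}$, then $\omega$ and $\Gamma(\nu)-1$ are $O(1/\log t)$ by \eqref{Delta}. With \eqref{Gomega} and Lemma \ref{osc}(ii), these two bounds complete the proof of (ii).
\end{proof}

\section{Scattering states}\label{secS}
We now compute how a solution of \eqref{ode} changes across each band. A {\em scattering state} at $(t,x)$ is a pair $(\phi,w)$ with $w\in Y$, $\phi_a\in\ell^\infty$, $\phi=\phi_aE+Rw$, and $w=V\phi$. The coupling condition in \eqref{formula} is not imposed. Let $\Gamma_j$ be equal to $\Gamma$ on $I_j$ and to $1$ elsewhere. Define $\vartheta(\nu)\in\T^d$ by $e^{i\vartheta_j}=\Gamma_j(\nu)$, $j<d$.

\begin{proposition}\label{away}
Let $\mathcal N$ be as in Lemma \ref{invert}. For large $t$ and $\nu\in\mathcal N$, every scattering state satisfies
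$$
\|w\|_Y\lesssim t^{-1/2}\|\phi_a\|_\infty,\qquad\|\phi_b-\Omega_{\theta-\vartheta(\nu)}\phi_a\|_1\lesssim\cE\|\phi_a\|_\infty .
$$
\end{proposition}
\begin{proof}
Let $\alpha=\phi_a$. One has $({\rm Id}-VR)w=V(\alpha E)$. By Lemma \ref{osc}(i), Lemma \ref{invert}(ii) applies with $c=\alpha_*\kappa$ and $\|f\|_Y\lesssim t^{-1}\|\alpha\|_\infty$. This gives the bound on $w$, and $w(\nu)=\alpha_*\kappa\omega+O(t^{-1}\|\alpha\|_\infty)$. Using Lemma \ref{osc}(i) again,
$$
e^{i\theta_j}\phi(b_j)=\alpha_j+2it\int_{I_j}\bar Ew=\big(1+2it|\kappa|^2\omega\,\delta_{j*}\big)\alpha_j+\mathsf f_j,\qquad\|\mathsf f\|_1\lesssim t^{-1/2}\|\alpha\|_\infty .\qedhere
$$
\end{proof}

\begin{proposition}\label{near}
Let $\mu$ be an eigenvalue of $L_{u_0}$ and $X'=x+2\mu t$. Let $\nu$ be in a small fixed neighborhood of $\mu$, and let $t$ be large. For every scattering state there is $r\in\C$ such that, with $\alpha=\phi_a-r\phi_a^\mu$, $\beta=\phi_b-r\phi^\mu_b$, and $N=\|\alpha\|_\infty+|r|$,
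\begin{gather}
\|w-rw^\mu\|_Y+\|\beta-\Omega_\theta\alpha\|_1\lesssim N/t,\label{near1}\\
\big(\cH(\mu)X'-\la i\partial_\lambda\phi^\mu,\phi^\mu\ra\big)r=i(\beta,\phi_b^\mu)-i(\alpha,\phi_a^\mu)+O(\la X'\ra N/t).\label{near2}
\end{gather}
\end{proposition}
\begin{proof}
Now $|\sigma|$ is bounded below on $\Sigma$. So $\|f/\sigma\|_{W^{1,1}}\lesssim\|f\|_Y$, and \eqref{ibp1} gives
\begin{equation}\label{Rgap}
\textstyle\sum_j\|Rf\|_{L^\infty(I_j)}\lesssim\|f\|_Y .
\end{equation}
Put $N'=\|\phi_a\|_\infty+\|w\|_Y$. By \eqref{ibp2}, $\|\phi-w/\sigma\|_{Y^*}\lesssim N'/t$. Hence
$$
(\lambda-V-\nu)(w/\sigma)=V(\phi-w/\sigma)=O(N'/t)\quad\text{in }L^2 .
$$
Let $r\phi^\mu$ be the orthogonal projection of $w/\sigma$ on the eigenspace. By the spectral theorem,
$$
\|w/\sigma-r\phi^\mu\|_{L^2}+|r||\nu-\mu|\lesssim N'/t .
$$
So $\phi^1:=\phi-r\phi^\mu$ is $O(N'/t)$ in $Y^*$, and $w-rw^\mu=V\phi^1$ is $O(N'/t)$ in $Y$. In particular $N'\lesssim N$ for large $t$.

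The function $\phi^1$ satisfies \eqref{duhamel} with $w$ replaced by $w-rw^\mu+r(\nu-\mu)\phi^\mu+\frac{ir}{2t}\partial_\lambda\phi^\mu$, which is $O(N/t)$ in $Y$. Thus \eqref{near1} follows from \eqref{Rgap}.

Pairing \eqref{ode} with $\phi^\mu$ gives $\la i\phi',\phi^\mu\ra=X'\la\phi,\phi^\mu\ra$. To obtain \eqref{near2}, insert $\phi=r\phi^\mu+\phi^1$, integrate the term containing $\partial_\lambda\phi^1$ by parts, and use \eqref{eigid}.
\end{proof}

For small $v$ we need bounds which hold for all $t\ge1$, with constants independent of $v$. They rest on the identity
\begin{equation}\label{delay}
\big(\sigma|\phi|^2-2\Re(w\bar\phi)\big)'=|\phi|^2-2\Re(w'\bar\phi).
\end{equation}
It holds because $\Re\big((\sigma\phi-w)\bar\phi'\big)=0$ by \eqref{duhamel}, and it does not contain $t$.

\begin{proposition}\label{small}
Let $d<\infty$, and let $\e$, defined in Theorem \ref{thm2}, be small. For $t\ge1$, $x\in\R$, and $\alpha\in\C^{d+1}$ there is a unique scattering state with $\phi_a=\alpha$. Define $S=S(t,x)$ by $(S\alpha)_j=\alpha_j+2it\int_{I_j}\bar Ew$. With constants depending only on $q_0$, the following holds.\\
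(i) $\|w\|_Y\lesssim\e|\alpha|$. The matrix $S$ is unitary and continuous in $(t,x)$, and its off-diagonal entries are $O(\e)$.\\
(ii) $S_{jj}=1+O(\e)$ if $t\le2$ or if $I_j$ is not active.\\
(iii) For $j<d$, $x\mapsto S_{jj}(t,x)$ has Lipschitz constant $O(\e)$ on the interval where $I_j$ is active.
\end{proposition}
\begin{proof}
{\em A priori bound.} Consider any scattering state, and write $\alpha^+_j=\alpha_j+2it\int_{I_j}\bar Ew$. From $(|\phi|^2)'=4t\Im(\phi\bar w)$ we get $|\alpha^+|^2-|\alpha|^2=4t\Im\la\phi,w\ra$. This holds for $\phi=\alpha E+Rw$ with $w\in\cS(\Sigma)$, and by density with $w\in Y$. As $w=V\phi$, we conclude that $|\alpha^+|=|\alpha|$.

Put $N=|\alpha|+\|w\|_Y$. Let $\lambda\in I_j$ with $|\sigma|\ge r_0$. We integrate the equation from the left end of $I_j$ if $\sigma<0$, and from the right end if $\sigma>0$. One integration by parts gives $|\phi(\lambda)|\lesssim N$. Hence $|\phi|\lesssim N$ at both ends of $J=\Sigma\cap[\nu-r_0,\nu+r_0]$, and \eqref{delay} yields $\|\phi\|_{L^2(J)}\lesssim N$. By \eqref{flat}, \eqref{ibp2}, and $\|\phi\|_{L^\infty}\lesssim t^{1/2}N$, it follows that $\|\phi\|_{Y^*}\lesssim N$. Since $\|V\|\lesssim\e$, we obtain $\|w\|_Y\lesssim\e|\alpha|$.

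{\em Items (i) and (ii).} By Lemma \ref{osc}(iii), ${\rm Id}-VR$ is a rank one perturbation of an invertible operator. It is injective by the a priori bound, hence bijective. This gives existence, uniqueness, and unitarity.

Along a convergent sequence of points $(t,x)$, the functions $w$ are bounded in $Y$, the functions $\phi$ are uniformly bounded, and the tails of $\int\bar Ew$ are uniformly small. Any locally uniform limit point is a scattering state, as one sees by testing against $\cS(\Sigma)$. By uniqueness, $S$ is continuous, and so is $\phi$, locally uniformly in $\lambda$.

By Lemma \ref{osc}(i), the $j$th row of $S-{\rm Id}$ is $O(\e)$ if $I_j$ is not active or if $t\le2$. The remaining row is orthogonal to the others, so its off-diagonal entries are $O(\e)$ too.

{\em Item (iii).} Here $\nu$ is bounded and $I_d$ is not active. Two integrations by parts give $\phi-\alpha^+_dE=w/\sigma+O(\sigma^{-3/2}\|w\|_Y)$ on $I_d$. This is $O(\e|\alpha|)$ in $L^1\cap L^\infty$. Let $(\tilde\phi,\tilde w)$ be the state at $(t,x-s)$ with data $\tilde\alpha$, and let $|\alpha|=|\tilde\alpha|=1$. Then
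$$
i(\phi\bar{\tilde\phi})'=s\,\phi\bar{\tilde\phi}-2t(w\bar{\tilde\phi}-\phi\bar{\tilde w}).
$$
The last term integrates to zero because $V$ is Hermitian. On $I_d$ one has $E\bar{\tilde E}=e^{-is(\lambda-a_d)}$, and $ie^{-isB}-s\int_0^Be^{-is\xi}d\xi=i$ for every $B$. With $\mathbb S={\rm diag}(e^{-i\theta_0},\dots,e^{-i\theta_{d-1}},1)S$, integration over $\Sigma$ therefore gives
$$
(\mathbb S\alpha,\tilde{\mathbb S}\tilde\alpha)-(\alpha,\tilde\alpha)=-is\sum_{j<d}\int_{I_j}\phi\bar{\tilde\phi}+O(\e|s|).
$$
By (i), $|\phi(b_j)|=|\alpha_j|+O(\e)$. So \eqref{delay} gives $\int_{I_j}|\phi|^2=k_j|\alpha_j|^2+O(\e)$ for $j<d$. By polarization and continuity, as $s\to0$,
$$
\tilde{\mathbb S}^*\mathbb S={\rm Id}-is\,{\rm diag}(k_0,\dots,k_{d-1},0)+O(\e|s|)+o(s).
$$
Since $\partial_x\theta_j=k_j$, this says that $S_{jj}(t,x)-S_{jj}(t,x-s)=O(\e|s|)+o(s)$. This proves (iii).
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{secproofs}
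It remains to combine Section \ref{secS} with the coupling condition in \eqref{formula}.

\smallskip
\noindent
{\em Proof of Theorem \ref{thm1}.} Statement (SR1) is Lemma \ref{invert}(i). We prove (SR2) and (SR3) together. Let $(\phi,w)$ be the scattering state of Proposition \ref{rep}. By Corollary \ref{rotate}, $q^\nu(t,x)=Q(\theta-\vartheta(\nu))$. Remove from $(-\infty,\Lambda]$ small open neighborhoods of its finitely many eigenvalues, and call the rest $\mathcal N$. Outside the neighborhood of $\mu$, the term $W_\mu$ in \eqref{main} is $O(1/t)$.

Let $\nu\in\mathcal N$. By Proposition \ref{away}, and since $M$ is bounded on $\ell^1$,
$$
\phi_a-M\Omega_{\theta-\vartheta(\nu)}\phi_a=\se+O(\cE\|\phi_a\|_\infty)\quad\text{in }\ell^1 .
$$
For large $t$, Lemma \ref{solv} shows first that $\phi_a$ is bounded. It then shows that $\phi_a$ is within $O(\cE)$ of the solution of \eqref{Q} at $\theta-\vartheta(\nu)$. As $\|w\|_Y\lesssim t^{-1/2}$, formula \eqref{formula} gives $u(t,x)=Q(\theta-\vartheta(\nu))+O(\cE)$.

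Let now $\nu$ be near an eigenvalue $\mu$, so that $q^\nu=q$. Take $\alpha,\beta,r,N$ from Proposition \ref{near}. By \eqref{formula}, \eqref{eigid}, and \eqref{near1},
$$
\alpha+r\sm=\se+M\beta,\qquad u(t,x)=2\Re\big((\Omega_\theta\alpha,\sq)+r\big)+O(N/t).
$$
The first identity and Lemma \ref{M}(i) give $(\beta,\phi_b^\mu)=(\alpha+r\sm,M\phi_b^\mu)$. Since $M\phi_b^\mu=\phi_a^\mu-\sm$, equation \eqref{near2} becomes
$$
(\cH(\mu)X'-c_\mu)r+i(\alpha,\sm)=O(\la X'\ra N/t),\qquad c_\mu:=\la i\partial_\lambda\phi^\mu,\phi^\mu\ra+i(\sm,M\phi_b^\mu).
$$
Moreover
$$
\Im c_\mu=\tfrac12\big(\|\phi_b^\mu\|^2-\|\phi_a^\mu\|^2\big)+\Re(\sm,M\phi_b^\mu)=-\tfrac12\|\sm\|^2 .
$$
Put $x_\mu=\Re c_\mu/\cH(\mu)$. Then $(\alpha,r)$ solves \eqref{system} with $X=X'-x_\mu$, $\mathsf f=\se+O(N/t)$, and $c=O(N/t)$. By Lemma \ref{solv}, $N\lesssim1$ and $u(t,x)=Q(\theta)+W_\mu(\theta,X)+O(1/t)$. \hfill$\square$

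\smallskip
\noindent
{\em Proof of Theorem \ref{thm2}.} For $j<d$, let $\Theta_j$ be the continuous argument of $S_{jj}$ on $[1,\infty)\times\R$ which is $O(\e)$ for $t\le2$. By Proposition \ref{small}(i), the state of Proposition \ref{rep} satisfies $\phi_b=\Omega_{\theta-\Theta}\phi_a+O(\e|\phi_a|)$ and $\|w\|_Y\lesssim\e|\phi_a|$. As above, Lemma \ref{solv} and \eqref{formula} give
$$
u=Q(\theta-\Theta)+O(\e)\qquad\text{for }t\ge1 .
$$
By Proposition \ref{small}(ii) and (iii),
\begin{equation}\label{slow}
|\Theta(t,x)-\Theta(t,x')|\lesssim\e\qquad\text{for }|x-x'|\le1 .
\end{equation}

We show that $\Theta_j$ is bounded. In this paragraph constants may depend on $v$. Consider the state whose $\phi_a$ is the $j$th unit vector. For $\nu\in\mathcal N$, Proposition \ref{away} gives $S_{jj}=\Gamma_j(\nu)+O(1/\log t)$. Near an eigenvalue, Proposition \ref{near} gives
$$
N\lesssim1+|r|,\qquad|r|\lesssim(\la X'\ra^{-1}+t^{-1})N,\qquad S_{jj}=1+O(|r|+N/t).
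$$
So there is $t_1$ such that, for $t\ge t_1$, one has $|S_{jj}-\Gamma_j(\nu)|\le1/2$ outside one $x$-interval of bounded length for each eigenvalue. On these intervals we use \eqref{slow}. A continuous argument of $\Gamma_j$ is bounded, because $\Gamma_j=1$ outside the compact set $I_j$. Hence the oscillation of $\Theta_j(t,\cdot)$ is bounded uniformly in $t\ge t_1$. For $t\le t_1$ the same follows from Proposition \ref{small}(ii) and (iii). Finally, $\Theta_j=O(\e)$ on the connected region $\nu<a_0-1$. Thus $\Theta_j$ is bounded.

For $t\le2$, \eqref{energy} gives $u-q=O(\e)$. We convolve $\Theta$ in $x$ with a fixed mollifier, and multiply it by a cutoff which vanishes for $t\le1$ and equals one for $t\ge2$. Since $Q$ is Lipschitz, (St1) follows from \eqref{slow}.

To prove (St2), note that ${\rm Id}-VK_\nu$ is invertible for small $\e$. The function
$$
\tau(\nu)=\big(({\rm Id}-VK_\nu)^{-1}V\delta_\nu\big)(\nu)=\frac1{2\pi}\int v|h_j|^2dx+O(\e^2),\qquad\nu\in I_j,
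$$
is continuous. It is real because $V$ and $K_\nu$ are Hermitian, and it has no zero by assumption. In the interior of $I_j$ one has $\omega_\infty=\tau/(1-\ell_\infty\tau)$ and $\Im\ell_\infty=\pi$. By \eqref{Gomega},
$$
\Gamma=\frac{1-\overline{\ell_\infty}\,\tau}{1-\ell_\infty\tau}.
$$
As $\nu$ runs from $a_j$ to $b_j$, $\Re\ell_\infty$ runs from $+\infty$ to $-\infty$. At some point $\tau\Re\ell_\infty=1$, and there $\Gamma=-1$. \hfill$\square$

\appendix
\section{The periodic Lax operator and Birkhoff coordinates}\label{appA}
The following results are quoted from \cite{GK,GKT}; see also \cite[Appendices A, B]{KM}. Let $q_0\in C^\infty(\T)$ be real and of mean zero. The eigenvalues of $L$ are simple, and $\lambda_n=n-\sum_{k>n}\gamma_k$ with $\gamma_k\ge0$. There is a unique orthonormal basis of eigenfunctions with
\begin{equation}\label{norm}
\la1|f_0\ra>0,\qquad\la f_n|e^{ix}f_{n-1}\ra>0\quad(n\ge1).
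\end{equation}
For $n\ge1$, the conditions $\gamma_n=0$, $\la1|f_n\ra=0$, and $f_n=e^{ix}f_{n-1}$ are equivalent. If $d<\infty$, then
\begin{equation}\label{ginf}
\lambda_n=n,\qquad f_n=e^{inx}g_\infty,\qquad g_\infty=e^{i\partial_x^{-1}q_0},\qquad n\ge n_d .
\end{equation}
The Birkhoff coordinates are
\begin{equation}\label{zeta}
\zeta_n=\kappa_n^{-1/2}\la1|f_n\ra,\qquad|\zeta_n|^2=\gamma_n,\qquad n\ge1,
\end{equation}
where $\kappa_n>0$ depends only on the spectrum. They define a bijection from the smooth real potentials of mean zero onto the rapidly decreasing sequences. The nonconstant traveling waves of mean zero are the potentials with $d=1$. They are given by $q_0=2k_0\Re\big(pe^{ik_0x}/(1-pe^{ik_0x})\big)$ with $0<|p|<1$.

\section{The Lax pair on the line and global existence}\label{appB}
The difference $\tilde u=u-q$ solves $\partial_t\tilde u=\partial_x(|D|\tilde u-\tilde u^2-2q\tilde u)$. The classical energy method provides a unique local solution belonging to all $H^m(\R)$ (see \cite{J} for much rougher data), and
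\begin{equation}\label{energy}
\tfrac d{dt}\|\tilde u\|_{H^m}\lesssim_{m,q_0}(1+\|\partial_x\tilde u\|_{L^\infty})\|\tilde u\|_{H^m}.
\end{equation}
The next lemma adapts the commutation relation of \cite{G} to our nondecaying solutions. For $z=x+i\eta$ with $\eta>0$, let $k_z(y)=\frac i{2\pi(y-\bar z)}$, so that $\hat k_z=e^{-i\bar z\xi}$ for $\xi>0$. Recall that $[f,g]=2\pi\int f\bar g$.

\begin{lemma}\label{psi}
On the interval of existence there are unitary operators $U(t)$ on $L^2_+(\R)$ with $L_{u(t)}=UL_{u_0}U^*$. Both $U$ and $U^*$ are bounded in every $H^m$-norm, $m\in\mathbb Z$. A unimodular multiple $\psi$ of $U(t)^*k_z$ belongs to ${\rm dom}\,G$ and satisfies \eqref{eqpsi} and
\begin{equation}\label{poisson}
[\psi,\psi]=\frac1{2\eta},\qquad2\eta\,[L_{u_0}\psi,\psi]=\frac1{2\eta}-u(t,z).
\end{equation}
\end{lemma}
\begin{proof}
One has $\partial_tL_u=[B_u,L_u]$ (commutator), with $B_u=i(T_{|D|u}-T_u^2)$ \cite{GK,G}. The verification uses only the Leibniz rule and the identity $T_fT_g=T_{fg}$, valid if $g$ or $\bar f$ has nonnegative frequencies. So it applies to our $u$. The operator $B_u$ is skew-adjoint and bounded in every $H^m$-norm. Solve $\partial_tU_0=B_uU_0$, $U_0(0)={\rm Id}$, and put $U=U_0e^{itL_{u_0}^2}$. This operator has the stated properties, and $\partial_tU=AU$ with
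$$
A=B_u+iL_u^2=i\big(D^2-2T_uD+T_{(|D|-D)u}\big).
$$
Let $Z=T_{e^{-i\xi y}}$, $\xi>0$, be the semigroup generated by $-iG$. It commutes with $T_{(|D|-D)u}$. Moreover $ZD=(D+\xi)Z$ and $ZT_u=T_uZ+ZT_u1_{[0,\xi]}(D)$. Hence
$$
ZA-AZ=i(2\xi L_u+\xi^2)Z-2iZT_uD1_{[0,\xi]}(D).
$$
After division by $\xi$, the last term is uniformly bounded and tends strongly to zero as $\xi\to0$. Integrating in time, we obtain $\xi^{-1}(U^*ZU-Z)f\to2itL_{u_0}f$ whenever $f$ belongs to all $H^m$.

Take $f=U^*k_z$, for which $U^*ZUf=e^{-i\bar z\xi}f$. It follows that $f\in{\rm dom}\,G$ and $Gf=\bar zf+2tL_{u_0}f$. The identities \eqref{poisson} are immediate for $k_z$ and $L_{u(t)}$, and $U$ is unitary. Finally, $|\hat f(0)|^2=-2\Im[Gf,f]=2\eta[f,f]=1$.
\end{proof}

\begin{corollary}
The solution $u$ is global.
\end{corollary}
\begin{proof}
By \eqref{energy} it suffices to bound $\|\partial_xu(t)\|_{L^\infty}$ for $t\le t_*$ in the interval of existence, for any given $t_*$. By \eqref{eqpsi},
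$$
\partial_\xi|\hat\psi|^2+2\eta|\hat\psi|^2\le4t|\hat\psi||\widehat{u_0\psi}|\qquad(\xi>0).
$$
Multiply by $(1+\xi)^6$ and integrate. For a fixed $\eta$, large in terms of $t_*$ and $u_0$, we get $\|\psi\|_{H^3}\lesssim1$ uniformly in $x$ and $t\le t_*$. Put $f=L_{u(t)}k_z$. Then $f$, $L_{u(t)}f$, and $L_{u(t)}^2f$ are bounded in $L^2$, and $u(t,z)$ is bounded by \eqref{poisson}.

Write $u(t)=u_++\overline{u_+}$ with $u_+$ bounded and holomorphic in the upper half-plane. Then $T_uk_z=(u_++\overline{u_+(z)})k_z$, and so
$$
u(t,y)+u(t,z)=2\Re\frac{Dk_z(y)-f(y)}{k_z(y)} .
$$
We evaluate this identity and its $y$-derivative at $y=x$, and use $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^2}\|g\|_{H^1}$. From $\|f\|_{H^1}\lesssim1+\|u\|_{L^\infty}$ we get $\|u\|_{L^\infty}^2\lesssim1+\|u\|_{L^\infty}$. So $u$ is bounded, and $f$ and $L_{u(t)}f$ are bounded in $H^1$. Then $\|f\|_{H^2}\lesssim1+\|\partial_xu\|_{L^\infty}$, and in the same way $\|\partial_xu\|_{L^\infty}^2\lesssim1+\|\partial_xu\|_{L^\infty}$.
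\end{proof}

\end{document}
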